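\documentclass[a4paper,11pt,leqno]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cD}{\mathscr D}
\newcommand{\cE}{\mathscr E}
\newcommand{\cF}{\mathscr F}
\newcommand{\cG}{\mathscr G}
\newcommand{\cL}{\mathscr L}
\newcommand{\cP}{\mathscr P}
\newcommand{\cS}{\mathscr S}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fX}{\mathfrak X}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\coh}{H}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
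\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\newtheorem*{introprop}{Proposition \ref{prop:integral}}
\newtheorem*{introcor}{Corollary \ref{cor:criterion}}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Measures on conjugacy classes and prime divisors\\ of class field towers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper we show that the degree of the Hilbert class field tower of a number field can be divisible by infinitely many primes. This happens for $\bQ(\sqrt[6]{-N})$ for all $N$ outside a set of density zero. For the proof we attach to a pro-$p$ tower of CM fields a $p$-adic measure on the conjugacy classes of its Galois group. If only finitely many primes divided the class numbers in the tower, this measure would have too many symmetries.
\end{abstract}

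\section{Introduction}

This paper deals with the question whether infinitely many different primes can divide the degree of the Hilbert class field tower of a single number field. We first construct a $p$-adic measure which detects primes other than $p$ in the class numbers of a pro-$p$ tower. We then use it to answer the question affirmatively.

\subsection*{Measures on conjugacy classes}

Let $p$ be an odd prime and $S$ a finite set of primes $\equiv 1 \bmod p$. Let $\cL/\bQ$ be the maximal pro-$p$ extension which is unramified outside $S$ and whose inertia groups have order at most $p$. It is totally real. Put $\Gamma := \Gal(\cL/\bQ)$. Let $k$ be an imaginary quadratic field with discriminant $d$ and character $\eps = \eps_d$. We call $d$ \emph{admissible} if
\[ d < -4, \qquad p \nmid h(k), \qquad \eps(q) = -1 \ \text{ for all } q \in S \cup \{p\}. \]
We are interested in the set $\cP_d$ of all primes which divide the relative class number $h^-(kL)$ for some finite Galois subextension $L$ of $\cL/\bQ$.

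For an Artin character $\chi$ of $\Gamma$ put
\[ \lambda_d(\chi) := \log_p \frac{L(0,\chi\eps)}{L(0,\bar\chi\eps)}, \qquad \nu_d(\chi) := \lambda_d(\chi) - \frac1p \lambda_d(\psi^p\chi), \]
where $\psi^p\chi$ is the virtual character $g \mapsto \chi(g^p)$. By linearity, $\nu_d$ assigns a number $\nu_d(C)$ to every open and closed subset $C \subseteq \Gamma$ which is stable under conjugation. We will deduce from the non-commutative main conjecture for totally real fields, in a case where it is a theorem, that $\nu_d$ is a measure:

\begin{introprop}
If $d$ is admissible, then $\nu_d(C) \in \bZ_p$ for all such $C$.
\end{introprop}

Suppose that $\cP_d$ is finite. Then some open subgroup of $\Gal(\bQ(\mu_{p^\infty})/\bQ)$ fixes the divisors of all the numbers $L(0,\chi\eps)$, and it follows that $\nu_d$ is invariant under a power map $g \mapsto g^\tau$ with $\tau \neq 1$. But a $\bZ_p$-valued measure cannot be spread evenly over an infinite orbit. Call $g \in \Gamma$ \emph{totally irrational} if it is not conjugate to $g^\tau$ for any $\tau \in \bZ_p \smallsetminus \{1\}$. We obtain the following criterion.

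\begin{introcor}
Let $d$ be admissible. Let $C$ be a coset of the Frattini subgroup of $\Gamma$ which consists of totally irrational elements, and assume $\nu_d(C) \neq 0$. Then for every $m \geq 1$ the set $\cP_d$ contains a prime $r \neq p$ whose order modulo $p^m$ is an odd divisor of $p-1$. In particular, $\cP_d$ is infinite.
\end{introcor}

\subsection*{Prime divisors of class field towers}

For a number field $K$ let $K = K_0 \subseteq K_1 \subseteq \cdots$ be its Hilbert class field tower and $K_\infty$ the union. Thus $K_\infty/K$ is the maximal unramified prosolvable extension, and a prime divides the supernatural number $[K_\infty:K]$ if and only if it divides one of the class numbers $h(K_n)$. Here is our main result.

\begin{thm}\label{thm:main} \mbox{}
\begin{itemize}
\item[(i)] For all positive integers $N$ outside a set of density zero, the field $K = \bQ(\sqrt[6]{-N})$ has the following property: for every $m \geq 1$ some prime $r \equiv 1 \bmod 3^m$ divides $[K_\infty:K]$. In particular, $[K_\infty:K]$ is divisible by infinitely many primes.
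\item[(ii)] There is a cyclic cubic field $F$ such that the same holds for $K = Fk$, for all $k$ in a set of imaginary quadratic fields of positive lower density. For these $K$ and every $m \geq 1$, some prime $r \equiv 1 \bmod 3^m$ divides the class numbers of all sufficiently high layers of the $3$-class field tower of $K$.
\end{itemize}
\end{thm}

By taking a compositum, one sees that every number field has an extension of degree at most $6$ whose class field tower has degree divisible by infinitely many primes.

To prove the theorem we verify the two hypotheses of Corollary \ref{cor:criterion} for $p=3$. The non-vanishing of $\nu_d(C)$ concerns only Dirichlet $L$-values and holds for almost all admissible $d$. The hypothesis on $C$ is more delicate. We need finite inertia groups in order that $\cL$ becomes unramified over a number field. So $\Gamma$ is generated by elements of order $p$, and all its open subgroups have finite abelianization. The Golod--Shafarevich inequality shows that $\Gamma$ is infinite for large $S$, but it does not even exclude that $\Gamma$ is a torsion group. We therefore prescribe the cubic residue symbols between the primes in $S$, in such a way that we can compute the relation module of the quotient of $\Gamma$ by any $g \in C$. This adapts the method of strongly free relations, due to Anick \cite{An} and applied to tame Galois groups by Labute \cite{Lab}, to groups with torsion.

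Let us compare the theorem with earlier results. Golod and Shafarevich \cite{GS} constructed fields with $p^\infty \mid [K_\infty:K]$ for any given $p$, and composita of such fields handle any finite set of primes. This method needs new ramification in $K/\bQ$ for each new prime. As far as we know, no field was known for which $[K_\infty:K]$ has infinitely many prime divisors. More is known when wild ramification of unbounded depth is allowed. The problem of determining the order of a Galois group with restricted ramification is raised by Milne in \cite{Mi}, I \S4. Chenevier and Clozel \cite{CC} proved that every integer divides the degree of the maximal extension of $\bQ$ unramified outside two given primes and $\infty$. Their fields are cut out by $\ell$-adic representations, which give neither solvable nor unramified towers. Closest to our result is the theorem of Washington \cite{Wa} that infinitely many primes divide the class numbers in the cyclotomic $\bZ_p$-extension of an imaginary abelian field. Theorem \ref{thm:main}(ii) is an analogue for an unramified tower, which is necessarily far from abelian.

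Our method has two limitations. It does not say which primes $r$ occur, nor whether $r^\infty$ divides the degree. It also does not reach quadratic fields. In this connection we mention that Shusterman and Zimmerman (\cite{SZ}, Question 1.6) ask whether the maximal unramified pro-odd extension of a real quadratic field always has a virtually pronilpotent Galois group. This would force its degree to have only finitely many prime divisors, and we do not decide it.

\subsection*{Notation}

We fix an isomorphism $\bC \cong \overline{\bQ}_p$. We write $\omega$ for the Teichm\"uller character, $\kappa$ for the $p$-adic cyclotomic character and $\log_p$ for the $p$-adic logarithm on the units of $\overline{\bQ}_p$, whose kernel consists of the roots of unity. For $\tau \in \bZ_p^\times$ let $\sigma_\tau$ be the automorphism of $\bQ(\mu_{p^\infty})$ which acts on $\mu_{p^\infty}$ by the $\tau$-th power. For a function $f$ on a pro-$p$ group and $\tau \in \bZ_p$ we put $(\psi^\tau f)(g) := f(g^\tau)$. Dirichlet characters are viewed as Galois characters via the arithmetic Frobenius. A subscript $\Sigma$ on an $L$-function means that the Euler factors at $\Sigma$ are removed. For a CM field $E$ with maximal real subfield $E^+$ we put $h^-(E) := h(E)/h(E^+)$. Density of a set of integers means natural density. We write $a \,\|\, N$ if $a \mid N$ and $a$ is prime to $N/a$.

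\subsection*{Outline of the paper}
In Section \ref{sec:measures} we define $\nu_d$ and prove its integrality. In Section \ref{sec:invariance} we relate its symmetries to the set $\cP_d$. Section \ref{sec:towers} contains the proof of Theorem \ref{thm:main}.

\section{Measures associated to $L$-values}\label{sec:measures}

Let $p,S,\cL,\Gamma$ be as in the introduction, and let $d$ be admissible, with field $k$ and character $\eps$. For an Artin character $\chi$ of $\Gamma$ we abbreviate $\alpha(\chi) := L(0,\chi\eps)$. This number is not zero, as $\chi\eps$ is totally odd. We begin by locating its divisor.

\begin{lm}\label{lm:divisor}
Let $L$ be a finite Galois subextension of $\cL/\bQ$ and $\chi$ a character of $\Gal(L/\bQ)$.
\begin{itemize}
\item[(i)] We have $\alpha(\chi) \in \bQ(\mu_{p^\infty})$ and $\sigma_\tau \alpha(\chi) = \alpha(\psi^\tau\chi)$ for $\tau \in \bZ_p^\times$.
\item[(ii)] The number $\alpha(\chi)$ is a unit at all primes not dividing $2h^-(kL)$.
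\end{itemize}
\end{lm}

\begin{proof}
We may assume that $\chi$ is irreducible. As $p$-groups are monomial, $\alpha(\chi)$ is then the value at $0$ of the $L$-function of a character of degree one of $\Gal(kL/L')$, for some subfield $L' \subseteq L$. So (i) is the theorem of Klingen and Siegel \cite{Si}.

The only roots of unity in $kL$ are $\pm1$. Indeed, suppose $\mu_n \subseteq kL$, where $n$ is $4$ or an odd prime. Since $k$ is the only quadratic subfield of $kL$, we get $k \subseteq \bQ(\mu_n)$ and $d = -n$. The prime dividing $n$ is then not in $S$, so it has ramification index $2$ in $kL$. Hence $n \in \{3,4\}$, contradicting $d<-4$.

By the integrality theorem of Deligne--Ribet and Cassou-Nogu\`es \cite{DR}, \cite{CN}, the value at $0$ of an abelian $L$-function of a totally real field becomes integral after multiplication by the number of roots of unity in the field cut out by the character. Thus $2\alpha(\chi)$ is an algebraic integer for each irreducible $\chi$. By the class number formula, $\prod_\chi \alpha(\chi)^{\chi(1)}$ equals $h^-(kL)$ up to a power of $2$. This gives (ii).
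\end{proof}

By (i) the quotient $\alpha(\chi)/\alpha(\bar\chi)$ is a unit at the unique prime of $\bQ(\mu_{p^\infty})$ above $p$. The irreducible Artin characters form a basis of the space of locally constant class functions $\Gamma \to \overline{\bQ}_p$. So the following makes sense.

\begin{Def}
Let $\lambda_d$ be the linear form on this space with $\lambda_d(\chi) = \log_p(\alpha(\chi)/\alpha(\bar\chi))$ for all Artin characters $\chi$. Put
\[ \nu_d(f) := \lambda_d(f) - \frac1p\lambda_d(\psi^p f). \]
If $C \subseteq \Gamma$ is open, closed and stable under conjugation, then $\nu_d(C)$ denotes the value of $\nu_d$ on its characteristic function.
\end{Def}

\begin{prop}\label{prop:integral}
If $d$ is admissible, then $\nu_d(C) \in \bZ_p$ for all such $C$.
\end{prop}

The proof rests on two known theorems. For a finite group $G$, a representation $\rho$ with character $\chi$ and $\theta \in \bZ_p[G]^\times$, write $\Det_\chi(\theta) := \det\rho(\theta)$. We extend this multiplicatively to virtual characters. The first theorem is the integrality of the logarithm of Oliver and Taylor.

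\begin{thm}[\cite{Ol} Theorem 6.2]\label{thm:oliver}
Let $G$ be a finite $p$-group and $\theta \in \bZ_p[G]^\times$. There are $n_c \in \bZ_p$, indexed by the conjugacy classes $c$ of $G$, such that for all characters $\chi$ of $G$
\[ \log_p \Det_\chi(\theta) - \frac1p \log_p \Det_{\psi^p\chi}(\theta) = \sum_c n_c\chi(c). \]
\end{thm}

For the second one, let $\bQ^{\rm cyc}$ be the cyclotomic $\bZ_p$-extension of $\bQ$. Let $\Omega/\bQ$ be a totally real Galois extension with group $\cG$, which is finite over $\bQ^{\rm cyc}$ and unramified outside a finite set of primes $\Sigma$. Let $\fX$ be the Galois group of the maximal abelian pro-$p$ extension of $\Omega$ unramified outside $\Sigma$. There is a canonical perfect complex $C^\bullet$ of $\bZ_p[[\cG]]$-modules whose cohomology groups are $\fX$ and $\bZ_p$. The canonical Ore set $\cS \subseteq \bZ_p[[\cG]]$ gives an exact sequence
\begin{equation}\label{eq:loc}
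K_1(\bZ_p[[\cG]]) \to K_1(\bZ_p[[\cG]]_\cS) \stackrel{\partial}{\to} K_0(\bZ_p[[\cG]],\bZ_p[[\cG]]_\cS).
\end{equation}
Elements of the middle group can be evaluated at continuous representations $\rho$ of $\cG$, and the value of the class of a unit $\vartheta \in \bZ_p[[\cG]]^\times$ is $\det\rho(\vartheta)$. For all this see \cite{Ka}, \S2.

\begin{thm}[Kakde \cite{Ka}, Ritter--Weiss \cite{RW}]\label{thm:kakde}
Assume that $\Omega$ is a finite $p$-extension of an abelian extension of $\bQ$ containing $\bQ^{\rm cyc}$. Then there is an element $z \in K_1(\bZ_p[[\cG]]_\cS)$ with $\partial z = -[C^\bullet]$ and
\[ z(\rho\kappa^n) = L_\Sigma(1-n,\rho) \]
for all Artin representations $\rho$ of $\cG$ and all positive integers $n$ divisible by $p-1$.
\end{thm}

In the references the hypothesis is the vanishing of a $\mu$-invariant. Under our assumption it holds by the theorem of Ferrero and Washington \cite{FW}. From now on let $\Sigma$ be the set consisting of $p$, the primes in $S$ and the primes dividing $d$.

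\begin{lm}\label{lm:unit}
Let $L$ be a finite Galois subextension of $\cL/\bQ$ with group $G$. There is a $\theta \in \bZ_p[G]^\times$ with $\Det_\chi(\theta) = L_\Sigma(0,\chi\eps)$ for all characters $\chi$ of $G$.
\end{lm}

\begin{proof}
The character $\eta := \eps\omega$ is even and non-trivial, and its order divides $p-1$. Let $\bQ_\eta$ be its field and $\Delta := \Gal(\bQ_\eta/\bQ)$. We apply Theorem \ref{thm:kakde} to $\Omega := \bQ_\eta L\bQ^{\rm cyc}$. As $L$ is unramified at $p$, we have $\cG = \Delta \times P$ with $P := G \times \Gal(\bQ^{\rm cyc}/\bQ)$. The ring $\bZ_p[[\cG]]$ is a product of copies of the local ring $\bZ_p[[P]]$, indexed by the characters of $\Delta$, and \eqref{eq:loc} decomposes accordingly.

We claim that the $\eta$-component of $C^\bullet$ is acyclic. As $\eta \neq 1$, it suffices by Nakayama's lemma to show that $\Hom_\cG(\fX,M) = 0$ for $M := \bF_p(\eta)$. Let $G_\Sigma$ be the Galois group of the maximal extension of $\bQ$ unramified outside $\Sigma \cup \{\infty\}$. All groups $\coh^i(\cG,M)$ vanish, so $\Hom_\cG(\fX,M) = \coh^1(G_\Sigma,M)$ by the Hochschild--Serre sequence. The Cartier dual of $M$ is $M' = \bF_p(\eps)$. For $q \in \Sigma$ the character $\eps$ is non-trivial on the decomposition group, so $\coh^2(\bQ_q,M) = 0$ by local duality. By Poitou--Tate duality (\cite{NSW} 8.6.7), $\coh^2(G_\Sigma,M)$ is therefore dual to the group of classes in $\coh^1(G_\Sigma,M')$ which are locally trivial at $\Sigma$. This group embeds into $\Hom(\Cl(k),\bF_p) = 0$. Further, $\coh^0(G_\Sigma,M) = 0$, and the global Euler characteristic of $M$ is trivial because $\eta$ is even (\cite{NSW} 8.7.4). Hence $\coh^1(G_\Sigma,M) = 0$, which proves the claim.

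By \eqref{eq:loc}, the $\eta$-component of $z$ comes from $K_1(\bZ_p[[P]])$. So it is the class of a unit $\vartheta$ of this local ring. For $s \in \bZ_p$ let $\theta_s \in \bZ_p[G]^\times$ be the image of $\vartheta$ under the ring homomorphism given by $(g,\gamma) \mapsto (\kappa\omega^{-1})(\gamma)^s g$. Then $\Det_\chi(\theta_s)$ is continuous in $s$, and it equals $L_\Sigma(1-s,\chi\eta)$ for positive integers $s$ divisible by $p-1$.

On the other hand, $\chi$ is a sum of monomial characters. So \cite{DR}, \cite{CN} provide a continuous function on $\bZ_p$ whose value at every positive integer $s$ is $L_\Sigma(1-s,\chi\eta\omega^{-s})$. The two functions agree on a dense set, hence at $s=1$. We take $\theta := \theta_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:integral}]
Choose a finite quotient $G$ of $\Gamma$ such that $C$ is the preimage of a subset of $G$. Let $\theta$ be as in Lemma \ref{lm:unit} and $\chi$ a character of $G$. The Euler factors of $\chi\eps$ at the primes dividing $d$ are trivial. Removing those at $S \cup \{p\}$ multiplies $\alpha(\chi)$ by a product of numbers $1+\zeta$ with $\zeta \in \mu_{p^\infty}$, and $\alpha(\bar\chi)$ by the product of the corresponding $1+\zeta^{-1}$. The quotient of these two products is a root of unity. Hence
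\[ \lambda_d(\chi) = \log_p\Det_\chi(\theta) - \log_p\Det_{\bar\chi}(\theta), \]
and the same holds for virtual characters. Now Theorem \ref{thm:oliver} gives
\[ \nu_d(f) = \sum_c n_c \bigl(f(c) - f(c^{-1})\bigr) \]
for all characters $f$ of $G$, and by linearity for all class functions $f$ on $G$.
\end{proof}

\section{Invariance properties of $\nu_d$}\label{sec:invariance}

We keep the setting of Section \ref{sec:measures}. If $\cP_d$ is small, then $\nu_d$ acquires a symmetry:

\begin{prop}\label{prop:invariant}
Assume that for some $m \geq 1$ no prime $r \neq p$ in $\cP_d$ has order modulo $p^m$ equal to an odd divisor of $p-1$. Then $\nu_d \circ \psi^\tau = \nu_d$ for some $\tau \in 1+p\bZ_p$ with $\tau \neq 1$.
\end{prop}

\begin{proof}
The order modulo $p^m$ of each $r \in \cP_d \smallsetminus \{p\}$ is even or divisible by $p$. This remains true if we enlarge $m$, so we may assume that it also holds for $r=2$. Put $\tau := 1+p^m$.

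The decomposition group of a prime $r \neq p$ in $\Gal(\bQ(\mu_{p^\infty})/\bQ) = \bZ_p^\times$ is the closed subgroup generated by $r$. It contains $-1$ if the order of $r$ modulo $p^m$ is even, and it contains $\tau$ if this order is divisible by $p$. The decomposition group of $p$ is everything. So each prime of $\bQ(\mu_{p^\infty})$ above $\cP_d \cup \{2\}$ is fixed by $\sigma_{-1}$ or by $\sigma_\tau$. Together with Lemma \ref{lm:divisor}(ii), this shows that for every Artin character $\chi$ the number
\[ u := \alpha(\chi)^{(\sigma_\tau - 1)(1-\sigma_{-1})} \]
is a unit at all finite primes. All its complex absolute values are $1$. By Kronecker's theorem, $u$ is a root of unity. By Lemma \ref{lm:divisor}(i) we get
\[ \lambda_d(\psi^\tau\chi) - \lambda_d(\chi) = \log_p u = 0. \]
As $\psi^\tau$ commutes with $\psi^p$, the proposition follows.
\end{proof}

The next lemma is a form of the classical fact that $\bZ_p$ carries no non-zero translation invariant $\bZ_p$-valued measure.

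\begin{lm}\label{lm:haar}
Let $C$ be a coset of the Frattini subgroup of $\Gamma$ which consists of totally irrational elements. If $\nu_d \circ \psi^\tau = \nu_d$ for some $\tau \in 1+p\bZ_p$ with $\tau \neq 1$, then $\nu_d(C) = 0$.
\end{lm}

\begin{proof}
The group $\Gamma$ is finitely generated, so $C$ is open and closed. It is stable under conjugation and under $g \mapsto g^\tau$. Fix $j \geq 0$ and put $\tau_j := \tau^{p^j} \neq 1$. For an open normal subgroup $U$ contained in the Frattini subgroup, let $C_U$ be the set of all $g \in C$ such that $g$ and $g^{\tau_j}$ are conjugate in $\Gamma/U$. These sets are closed and decrease with $U$. Their intersection is empty, since two elements which are conjugate in all finite quotients are conjugate in $\Gamma$. By compactness, $C_U = \emptyset$ for some $U$.

The map $c \mapsto c^\tau$ is a permutation of $p$-power order of the conjugacy classes of $\Gamma/U$ lying in the image of $C$. Its $p^j$-th power has no fixed point, so the length of each orbit is divisible by $p^{j+1}$. The preimages in $\Gamma$ of the classes in one orbit all have the same measure, which lies in $\bZ_p$ by Proposition \ref{prop:integral}. Hence $\nu_d(C) \in p^{j+1}\bZ_p$ for every $j$.
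\end{proof}

Combining Proposition \ref{prop:invariant} and Lemma \ref{lm:haar}, we obtain:

\begin{cor}\label{cor:criterion}
Let $d$ be admissible. Let $C$ be a coset of the Frattini subgroup of $\Gamma$ which consists of totally irrational elements, and assume $\nu_d(C) \neq 0$. Then for every $m \geq 1$ the set $\cP_d$ contains a prime $r \neq p$ whose order modulo $p^m$ is an odd divisor of $p-1$. In particular, $\cP_d$ is infinite.
\end{cor}

\section{Prime divisors of class field towers}\label{sec:towers}

In this section $p=3$, and $\zeta$ is a fixed primitive cube root of unity. The conclusion of Corollary \ref{cor:criterion} now reads $r \equiv 1 \bmod 3^m$.

\subsection{Complements on tame Galois groups}

We will use sets of $32$ primes, arranged in $16$ pairs around a circle. We have not tried to minimize these numbers. Put $I := \bZ/16\bZ \times \{0,1\}$ and $B_t := \{t\} \times \{0,1\}$ for $t \in \bZ/16\bZ$.

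\begin{Def}
A \emph{linked set} is a set $S = \{q_i \colon i \in I\}$ of $32$ primes $\equiv 1 \bmod 3$, together with cubic Dirichlet characters $\chi_i$ of conductor $q_i$, such that for all $i \neq j$
\begin{equation}\label{eq:linking}
\chi_j(q_i) = \begin{cases} \zeta & \text{if } i \in B_t \text{ and } j \in B_{t+1} \text{ for some } t, \\ 1 & \text{otherwise.} \end{cases}
\end{equation}
\end{Def}

Linked sets exist, since by the following standard lemma (cf.\ \cite{Lab}) their primes can be chosen one after the other.

\begin{lm}\label{lm:cheb}
Let $\chi_1,\dots,\chi_n$ be cubic characters with distinct prime conductors $q_1,\dots,q_n$, and let $u_i,v_i \in \mu_3$. Let $Q$ be the set of primes $q \equiv 1 \bmod 3$ for which there is a cubic character $\chi$ of conductor $q$ with $\chi_i(q) = u_i$ and $\chi(q_i) = v_i$ for all $i$. Then $\sum_{q \in Q} q^{-1} = \infty$.
\end{lm}

\begin{proof}
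Consider the extension of $\bQ(\zeta)$ cut out by the $\chi_i$, and the one generated by the $\sqrt[3]{q_i}$. Both have group $(\bZ/3\bZ)^n$. They are linearly disjoint, because complex conjugation acts on the first group by $1$ and on the second by $-1$. By Chebotarev's theorem, the primes $\fq$ of $\bQ(\zeta)$ of degree one with prescribed Frobenius in both extensions have positive density. Take for $q$ the norm of $\fq$ and for $\chi$ the cubic residue symbol modulo $\fq$.
\end{proof}

Let $S$ be a linked set. In the Galois group of the maximal pro-$3$ extension of $\bQ$ unramified outside $S$, choose a generator $x_i$ of an inertia group at $q_i$ with $\chi_i(x_i) = \zeta$. In the corresponding decomposition group choose a Frobenius lift $y_i$ with $\chi_i(y_i) = 1$. By a theorem of Koch (\cite{Ko} \S11.4, see also \cite{Lab}), the $x_i$ generate this Galois group minimally, and the relations $y_ix_iy_i^{-1} = x_i^{q_i}$ define it. Here $y_i$ is lifted to the free pro-$3$ group $\cF$ on the $x_i$. Dividing by the $x_i^3$, we obtain
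\begin{equation}\label{eq:presentation}
\Gamma = \langle\, x_i \ (i \in I) \mid x_i^3,\ [x_i,y_i] \ (i \in I) \,\rangle, \qquad y_i \equiv \prod_{j \in B_{t+1}} x_j \quad \text{for } i \in B_t,
\end{equation}
where $[x,y] = xyx^{-1}y^{-1}$. The congruence is modulo the Frattini subgroup of $\cF$ and follows from \eqref{eq:linking}. We will apply Corollary \ref{cor:criterion} to the Frattini coset of $\prod_i x_i$, that is, to
\[ C := \{ g \in \Gamma \colon \chi_i(g) = \zeta \text{ for all } i \in I \}. \]

\subsection{Some reduction steps}

Let $\cD$ be the set of negative squarefree integers $d \equiv 1 \bmod 4$. We deduce Theorem \ref{thm:main} from the following two propositions, which are proved in Subsections \ref{sec:powers} and \ref{sec:nonvanishing}. In both, $S$ is a fixed linked set.

\begin{prop}\label{prop:irrational}
Every element of $C$ is totally irrational.
\end{prop}

\begin{prop}\label{prop:nonvanishing}
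The set of admissible $d \in \cD$ with $\nu_d(C) = 0$ has density zero.
\end{prop}

We call $d \in \cD$ \emph{good for $S$} if it is admissible and $\nu_d(C) \neq 0$.

\medskip
\emph{Step 1.} Let $d$ be good for $S$ and $k = \bQ(\sqrt d)$. Let $K$ be a totally imaginary number field in which all ramification indices above $S$ are divisible by $3$, and all those above the prime divisors of $d$ are even. Put $K' := Kk$. By Abhyankar's lemma, $K'/K$ and $K'\cL/K'$ are everywhere unramified.

Let $3^m \geq [K:\bQ]$. By Corollary \ref{cor:criterion} and Proposition \ref{prop:irrational}, there are a prime $r \equiv 1 \bmod 3^m$ and a finite Galois subextension $L$ of $\cL/\bQ$ with $r \mid h(kL)$. Every sufficiently high layer $E$ of the $3$-class field tower of $K'$ contains $K'L$. The degree $[E:kL]$ is a power of $3$ times a number $\leq [K:\bQ] < r$, so it is prime to $r$. Hence $r \mid h(E)$. The Hilbert class field of $E$ lies in $K_\infty$, and so $r$ divides $[K_\infty:K]$.

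\medskip
\emph{Step 2.} Fix $S$. For $y \geq \max S$ let $\cE_y$ be the set of all $|d|$ such that $d$ is good for $S$ and has no prime factor $\leq y$. We claim that the lower density of $\cE_y$ is at least
\begin{equation}\label{eq:lowerdensity}
c_0 \prod_{q \leq y} (1-q^{-1}), \qquad c_0 := 2^{-36}.
\end{equation}
Let $M$ be $4$ times the product of the odd primes $\leq y$. The conditions $d \equiv 1 \bmod 4$ and $\eps_d(q) = -1$ for $q \in S \cup \{3\}$ select a fraction $2^{-34}$ of the invertible classes modulo $M$. In each of these classes at least half of the negative integers are squarefree. By the theorem of Davenport--Heilbronn, in the form given by Nakagawa and Horie \cite{NH}, the order of the $3$-torsion of $\Cl(\bQ(\sqrt d))$ has mean $2$ over the negative fundamental discriminants in such a class. So those with class number prime to $3$ have relative lower density at least $1/2$. Now Proposition \ref{prop:nonvanishing} gives the claim.

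Let $F$ be the cyclic cubic field of the character $\prod_i\chi_i$. It is ramified at all primes of $S$, so Step 1 applies to $K = K' = F(\sqrt d)$ for every good $d$. This proves Theorem \ref{thm:main}(ii).

\medskip
\emph{Step 3.} We show that for fixed $S$, almost every $N$ satisfies $|d| \,\|\, N$ for some good $d$. Let $a$ run through the positive integers without prime factors $>y$. The sets $a\cE_y$ are disjoint and $\sum_a a^{-1} = \prod_{q \leq y}(1-q^{-1})^{-1}$. So by \eqref{eq:lowerdensity} the set of multiples of elements of $\cE_y$ has lower density at least $c_0$. By a theorem of Davenport and Erd\H{o}s \cite{DE}, the lower density of the set of multiples of any set of positive integers is the supremum of the corresponding densities for its finite subsets. Hence $\cE_y$ has a finite subset whose multiples have density at least $c_0/2$.

Repeat this with a new value of $y$ exceeding all numbers chosen so far. After $n$ rounds we have $n$ finite subsets of the original set $\cE_y$, and elements of different subsets are coprime. By the Chinese remainder theorem, the integers divisible by none of these elements have density at most $(1-c_0/2)^n$. Thus almost every $N$ has a divisor $e \in \cE_y$. We have $e \,\|\, N$ unless $N$ is divisible by the square of a prime $>y$, and such $N$ have upper density $O(1/y)$. Letting $y \to \infty$ gives the assertion.

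\medskip
\emph{Step 4.} Order the set $I$. By a \emph{segment} of length $n$ we mean a choice of distinct $q_i$ and of $\chi_i$ for the first $n$ indices, which satisfies \eqref{eq:linking}. Say that $N$ \emph{contains} the segment if $q_i \,\|\, N$ for these indices. We claim that for $0 \leq n \leq 32$ and $\delta>0$ there are finitely many segments of length $n$ such that the $N$ containing none of them have density $<\delta$.

This is trivial for $n=0$. Given a segment of length $n<32$, the primes which extend it have a divergent sum of reciprocals by Lemma \ref{lm:cheb}. For a finite set $Q$ of them, the $N$ such that $q \,\|\, N$ holds for no $q \in Q$ have density $\prod_{q \in Q}(1-q^{-1}+q^{-2})$. This can be made arbitrarily small. Doing so for each of finitely many segments proves the claim by induction.

Take $n=32$ and apply Step 3 to each of the finitely many linked sets obtained. As $\delta$ is arbitrary, for almost every $N$ there are a linked set $S$ and a $d$ good for $S$, such that all primes in $S$ and all primes dividing $d$ divide $N$ exactly once. These primes are totally ramified in the totally imaginary sextic field $\bQ(\sqrt[6]{-N})$. So Step 1 applies, and Theorem \ref{thm:main}(i) follows.

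\subsection{A graded algebra}

To prepare the proof of Proposition \ref{prop:irrational} we study the leading terms of the relations \eqref{eq:presentation}, together with that of an element of $C$. Let $R$ be the graded associative $\bF_3$-algebra with generators $X_i$ $(i \in I)$ of degree one and relations
\[ X_i^3 = 0, \qquad X_iZ_{t+1} = Z_{t+1}X_i \ \ (i \in B_t), \qquad \sum_{i \in I} X_i = 0, \qquad \text{where } Z_t := \sum_{i \in B_t} X_i. \]
Let $R_+$ be its augmentation ideal. We have a sequence of left $R$-modules
\begin{equation}\label{eq:gradedseq}
\bigoplus_{i \in I} RX_i \oplus R \stackrel{\varphi_R}{\longrightarrow} \bigoplus_{j \in I} RX_j \longrightarrow R_+ \longrightarrow 0,
\end{equation}
in which the second map is the sum and
\[ \varphi_R\bigl((b_i)_i,a\bigr)_j := \Bigl(a + \sum_{i \in B_{t-1}} b_i\Bigr)X_j - b_jZ_{t+1} \qquad \text{for } j \in B_t. \]
This sequence is exact. Indeed, write each defining relation in the free algebra as $\sum_j f_jX_j$. The resulting vectors $(f_j)_j$ generate the kernel of $R^I \to R_+$, $(a_j)_j \mapsto \sum_j a_jX_j$. So the vectors $(f_jX_j)_j$ generate the kernel of the sum map. They are zero for the relations $X_i^3$, and for the other relations they generate the image of $\varphi_R$.

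\begin{lm}\label{lm:graded}
The map $\varphi_R$ is injective.
\end{lm}

\begin{proof}
The algebra $R$ is the restricted enveloping algebra of the restricted Lie algebra with the same presentation. By the Poincar\'e--Birkhoff--Witt theorem (\cite{Ja} V \S7), $R$ is a free right module over any subalgebra generated by elements of this Lie algebra. We use this to prove two statements for each $t$.

(a) \emph{If $e \in R$ and $eZ_t \in RZ_{t+1}$, then $e \in RZ_{t+1}$.} Let $W := \bF_3\langle U_0,U_1\rangle/(U_0^3,U_1^3)$. There is a homomorphism $R \to W \otimes W$ with
\[ X_{(t,v)} \mapsto U_v \otimes 1, \quad X_{(t+1,v)} \mapsto 1 \otimes U_v, \quad X_{(t+8,v)} \mapsto -U_v \otimes 1, \quad X_{(t+9,v)} \mapsto -1 \otimes U_v \]
for $v = 0,1$, which sends all other generators to zero. The element $U_0+U_1$ is not nilpotent, as its powers contain the alternating words. So the commuting elements $Z_t,Z_{t+1}$ generate a polynomial ring in two variables. Statement (a) holds in this ring, and hence in the free module $R$ over it.

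(b) \emph{For $J := B_{t-1} \cup B_{t+1} \cup B_{t+3} \cup B_{t+5}$ the sum $\sum_{i \in J} RX_i$ is direct.} Let $W'$ be the algebra with generators $X_i$ $(i \in J)$ and relations $X_i^3 = 0$. The natural map $W' \to R$ has a left inverse: for $(u,v) \in J$ send $X_{(u,v)}$ to itself and $X_{(u+8,v)}$ to $-X_{(u,v)}$, and send all other generators to zero. The commutator relations hold because of any two neighbouring pairs one is sent to zero. So $W'$ is a subalgebra of $R$. The words without three equal consecutive letters form a basis of $W'$, so the sum $\sum_{i \in J} W'X_i$ is direct. Now (b) follows from the freeness of $R$ over $W'$.

Let $((b_i)_i,a)$ lie in the kernel of $\varphi_R$, and put $c_t := \sum_{i \in B_t} b_i$. Adding the two components indexed by $B_t$ gives $(a+c_{t-1})Z_t = c_tZ_{t+1}$. By (a),
\begin{equation}\label{eq:membership}
a + c_{t-1} \in RZ_{t+1} \subseteq \sum_{i \in B_{t+1}} RX_i \qquad \text{for all } t.
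\end{equation}
So $a$ lies in the sum of the $RX_i$ with $i \in B_{t-1} \cup B_{t+1}$. Replacing $t$ by $t+4$, we see that it also lies in the sum of those with $i \in B_{t+3} \cup B_{t+5}$. By (b) we get $a=0$. Then \eqref{eq:membership} and (b) give $b_i = 0$ for $i \in B_{t-1}$ and all $t$.
\end{proof}

\subsection{Dealing with conjugate powers}\label{sec:powers}

We now prove Proposition \ref{prop:irrational}. Fix $g \in C$ and a lift $\tilde g \in \cF$. Let $\Gamma'$ be the quotient of $\Gamma$ by the closed normal subgroup generated by $g$. Put $\Lambda := \bZ_3[[\Gamma']]$ and $A := \bF_3[[\Gamma']]$, and let $\fm$ be the augmentation ideal of $A$. In both rings we write $X_i := x_i-1$ and $Y_i := y_i-1$. These two elements commute.

Let $(e_i)_i$ be the standard basis of $\Lambda^I$. Let $D \colon \cF \to \bigoplus_j \Lambda X_j \subseteq \Lambda^I$ be the continuous map with
\[ D(uv) = D(u) + uD(v), \qquad D(x_i) = X_ie_i. \]
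Its $j$-th component is the $j$-th Fox derivative multiplied on the right by $X_j$. From $D(x_iy_i) = D([x_i,y_i]) + D(y_ix_i)$ and $(1+x_i+x_i^2)X_i = 0$ we get
\begin{equation}\label{eq:fox}
D([x_i,y_i]) = X_i\bigl(D(y_i) - Y_ie_i\bigr), \qquad D(x_i^3) = 0.
\end{equation}
Define
\[ \varphi_\Lambda \colon \bigoplus_i \Lambda X_i \oplus \Lambda \to \bigoplus_j \Lambda X_j, \qquad \bigl((b_i)_i,a\bigr) \mapsto \sum_i b_i\bigl(D(y_i) - Y_ie_i\bigr) + aD(\tilde g), \]
and define $\varphi_A$ by the same formula over $A$. The Fox derivatives of the defining relations of $\Gamma'$ generate the kernel of $A^I \to \fm$, $(a_j)_j \mapsto \sum_j a_jX_j$. So by \eqref{eq:fox} we have an exact sequence
\begin{equation}\label{eq:filteredseq}
\bigoplus_i AX_i \oplus A \stackrel{\varphi_A}{\longrightarrow} \bigoplus_j AX_j \longrightarrow \fm \longrightarrow 0.
\end{equation}

\begin{lm}\label{lm:injective}
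The maps $\varphi_A$ and $\varphi_\Lambda$ are injective.
\end{lm}

\begin{proof}
Let $\gr A$ be the graded ring of the $\fm$-adic filtration. By \eqref{eq:presentation} and the definition of $C$ there is a surjection $R \to \gr A$, which is bijective in degrees $\leq 1$. We first show that it is an isomorphism.

By the theorem of Jennings, Lazard and Quillen (\cite{Qu}, \cite{Laz} Appendice A.3), $\gr A$ is a restricted enveloping algebra. The class of $X_i$ is a non-zero element of the underlying Lie algebra, with cube zero. So $\gr A$ is free over $\bF_3[X_i]/(X_i^3)$, and the left annihilator of $X_i$ in $\gr A$ is $(\gr A)X_i^2$. Thus if $a \in \fm^s$ and $aX_i \in \fm^{s+2}$, then $a \in \fm^{s+1} + AX_i^2$ and $aX_i \in \fm^{s+1}X_i$. This shows
\begin{equation}\label{eq:grideal}
\fm^sX_i/\fm^{s+1}X_i \ \cong\ (\gr^s A)X_i \ \cong\ \gr^sA/(\gr^{s-2}A)X_i^2.
\end{equation}
The same holds for $R$ and $R_+$ in place of $A$ and $\fm$.

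Assume that $R \to \gr A$ is bijective in degrees $<n$, where $n \geq 2$. Tensor \eqref{eq:filteredseq} with $A/\fm^n$. Since $\varphi_A$ maps $\bigoplus_i \fm^{n-1}X_i$ into $\bigoplus_j \fm^nX_j$, we obtain
\[ \dim \fm/\fm^{n+1} \ \geq\ \sum_j \dim AX_j/\fm^nX_j - \sum_i \dim AX_i/\fm^{n-1}X_i - \dim A/\fm^n. \]
By \eqref{eq:grideal} the right hand side depends only on $\gr A$ in degrees $<n$. So it equals the corresponding expression for $R$. By \eqref{eq:gradedseq} and Lemma \ref{lm:graded}, this expression is $\dim R_+/R_+^{n+1}$. Hence $R \to \gr A$ is also bijective in degree $n$, and by induction it is an isomorphism.

By \eqref{eq:grideal}, the leading term of a non-zero element of $\bigoplus_i AX_i \oplus A$ lies in $\bigoplus_i RX_i \oplus R$. The map induced by $\varphi_A$ on leading terms, which raises degrees by one, is $\varphi_R$. So $\varphi_A$ is injective by Lemma \ref{lm:graded}.

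Finally, let $((b_i)_i,a) \in \ker\varphi_\Lambda$. By the injectivity of $\varphi_A$, the elements $a$ and $b_i$ lie in $3\Lambda$. The module $\Lambda/\Lambda X_i = \bZ_3[[\Gamma'/\langle x_i\rangle]]$ is torsion-free, so $b_i \in 3\Lambda X_i$. As the target of $\varphi_\Lambda$ is torsion-free, we get $\ker\varphi_\Lambda = 3\ker\varphi_\Lambda$. Hence the kernel is zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:irrational}]
Suppose that $hgh^{-1} = g^\tau$ with $h \in \Gamma$ and $\tau \in \bZ_3$. Lift $h$ to $\tilde h \in \cF$ and put $w := \tilde h\tilde g\tilde h^{-1}\tilde g^{-\tau}$. On the kernel of $\cF \to \Gamma'$ the map $D$ is a continuous homomorphism, and $D(uvu^{-1}) = uD(v)$ for $v$ in this kernel and $u \in \cF$. Therefore
\[ D(w) = (h-\tau)D(\tilde g). \]
On the other hand, $w$ lies in the closed normal subgroup generated by the $x_i^3$ and the $[x_i,y_i]$. By \eqref{eq:fox} we get $D(w) = \varphi_\Lambda((b_i)_i,0)$ for some $b_i \in \Lambda X_i$. Lemma \ref{lm:injective} now gives $h - \tau = 0$ in $\Lambda$. Applying the augmentation, we find $\tau=1$.
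\end{proof}

\subsection{Non-vanishing of the measure}\label{sec:nonvanishing}

We still have to show Proposition \ref{prop:nonvanishing}. The abelianization of $\Gamma$ is $(\bZ/3\bZ)^{32}$. So the characteristic function of $C$ is $3^{-32}\sum_\chi \bar\chi(C)\chi$, where $\chi$ runs through the characters of degree one. For these, $\psi^3\chi$ is trivial and hence $\nu_d(\chi) = \lambda_d(\chi) = -\lambda_d(\bar\chi)$. Let $\Xi$ be the set of those $\chi$ with $\chi(C) = \zeta$. The terms with $\chi(C) = 1$ cancel, and for admissible $d$ we obtain
\[ \nu_d(C) = 3^{-32}(\bar\zeta - \zeta)\log_3(\beta/\bar\beta), \qquad \beta := \prod_{\chi \in \Xi} L(0,\chi\eps_d) \in \bQ(\zeta)^\times. \]
If $\nu_d(C) = 0$, then $\beta/\bar\beta$ is a root of unity in $\bQ(\zeta)$, and so $\beta^6$ is real.

Let $\fg$ denote the Gauss sum. The conductor $f_\chi$ of $\chi$ is prime to $d$, so
\[ L(0,\chi\eps_d) = \frac{\fg(\chi\eps_d)}{\pi \sqrt{-1}}\,L(1,\bar\chi\eps_d), \qquad \fg(\chi\eps_d) = \chi(|d|)\,\eps_d(f_\chi)\,\fg(\chi)\sqrt{d}. \]
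Hence $\nu_d(C) = 0$ implies that
\begin{equation}\label{eq:real}
\Bigl(\prod_{\chi \in \Xi} \fg(\chi)\,L(1,\bar\chi\eps_d)\Bigr)^6 \in \bR.
\end{equation}
This condition makes sense for all $d \in \cD$, if $\bar\chi\eps_d$ is read as a possibly imprimitive character. We show that it holds only on a set of density zero.

Let $\xi_q$, for $q$ prime, be independent random variables. For odd $q$ let $\xi_q$ be $0$ with probability $1/(q+1)$, and otherwise $\pm1$ with equal probabilities. Let $\xi_2$ be $\pm1$ with equal probabilities. For $d$ chosen uniformly in $\cD \cap [-T,0]$ and $T \to \infty$, any finite family of values $\eps_d(q)$ converges in law to the corresponding family of the $\xi_q$. The following lemma is a standard variant of a theorem of Chowla and Erd\H{o}s \cite{CE}. We include its proof.

\begin{lm}\label{lm:law}
As $T \to \infty$, the vector $(L(1,\bar\chi\eps_d))_{\chi \in \Xi}$ converges in law to $(L_\chi)_{\chi \in \Xi}$, where
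\[ L_\chi := \prod_q \bigl(1-\bar\chi(q)\xi_q q^{-1}\bigr)^{-1}. \]
\end{lm}

\begin{proof}
The series $\sum_q \bar\chi(q)\xi_q/q$ converges almost surely. So the product converges almost surely to a non-zero limit. Extend $\xi$ completely multiplicatively. The expectation of $\xi_n\xi_{n'}$ is zero unless $nn'$ is a square, and
\[ \delta(y) := \sum_{\substack{n,n'>y \\ nn' \text{ a square}}} \frac{1}{nn'} \]
is finite and tends to zero as $y \to \infty$. So $\sum_n \bar\chi(n)\xi_n/n$ converges unconditionally in mean square. Its sum is $L_\chi$, since the partial Euler products are subsums exhausting it.

For fixed $y$, the sums $\sum_{n \leq y}\bar\chi(n)\eps_d(n)/n$ converge jointly in law to the sums $\sum_{n \leq y}\bar\chi(n)\xi_n/n$. It remains to bound the tails. Put $V := T^{2/3}$. The character $\bar\chi\eps_d$ is odd and has modulus $O(T)$. So by the P\'olya--Vinogradov inequality the terms with $n>V$ contribute $O(T^{-1/6}\log T)$. For the other terms we extend the summation to all $d \equiv 1 \bmod 4$ in $[-T,0]$, using the Kronecker symbol. If $nn'$ is not a square, the sum of $\bigl(\frac{d}{nn'}\bigr)$ over these $d$ is $O(\sqrt{nn'}\log T)$, again by P\'olya--Vinogradov. Therefore
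\[ \sum_{d \in \cD \cap [-T,0]} \Bigl|\sum_{y<n\leq V} \frac{\bar\chi(n)\eps_d(n)}{n}\Bigr|^2 \ \ll\ T\delta(y) + V\log T. \]
As $\cD$ has positive density, the lemma follows by letting first $T$ and then $y$ tend to infinity.
\end{proof}

The argument of $\prod_{\chi \in \Xi}\fg(\chi)L_\chi$ is a constant plus the almost surely convergent sum of the independent variables
\[ w_q := -\sum_{\chi \in \Xi} \operatorname{Im}\log\bigl(1-\bar\chi(q)\xi_qq^{-1}\bigr). \]
By Dirichlet's theorem, infinitely many primes $q$ have their Frobenius in $C$. For these,
\[ w_q = -\#\Xi \cdot \operatorname{Im}\log(1-\bar\zeta\xi_qq^{-1}) \]
determines $\xi_q$, and so takes no value with probability greater than $1/2$. By a theorem of L\'evy \cite{Le}, a convergent sum of independent random variables has no atoms if the product of the largest point masses of the summands is zero. Hence $\sum_q w_q$ has no atoms.

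It follows that $\prod_\chi \fg(\chi)L_\chi$ lies in the closed set $\{u \in \bC \colon u^6 \in \bR\}$ with probability zero. By Lemma \ref{lm:law}, the set of $d \in \cD$ satisfying \eqref{eq:real} has density zero. Proposition \ref{prop:nonvanishing} is proved, and with it Theorem \ref{thm:main}. \qed

\begin{thebibliography}{NSW}

\bibitem[An]{An} D. Anick, \emph{Non-commutative graded algebras and their Hilbert series}, J. Algebra 78 (1982), 120--140.

\bibitem[CN]{CN} P. Cassou-Nogu\`es, \emph{Valeurs aux entiers n\'egatifs des fonctions z\^eta et fonctions z\^eta $p$-adiques}, Invent. Math. 51 (1979), 29--59.

\bibitem[CC]{CC} G. Chenevier, L. Clozel, \emph{Corps de nombres peu ramifi\'es et formes automorphes autoduales}, J. Amer. Math. Soc. 22 (2009), 467--519.

\bibitem[CE]{CE} S. Chowla, P. Erd\H{o}s, \emph{A theorem on the distribution of the values of $L$-functions}, J. Indian Math. Soc. 15 (1951), 11--18.

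\bibitem[DE]{DE} H. Davenport, P. Erd\H{o}s, \emph{On sequences of positive integers}, J. Indian Math. Soc. 15 (1951), 19--24.

\bibitem[DR]{DR} P. Deligne, K. Ribet, \emph{Values of abelian $L$-functions at negative integers over totally real fields}, Invent. Math. 59 (1980), 227--286.

\bibitem[FW]{FW} B. Ferrero, L. Washington, \emph{The Iwasawa invariant $\mu_p$ vanishes for abelian number fields}, Ann. of Math. 109 (1979), 377--395.

\bibitem[GS]{GS} E. Golod, I. Shafarevich, \emph{On the class field tower}, Izv. Akad. Nauk SSSR Ser. Mat. 28 (1964), 261--272.

\bibitem[Ja]{Ja} N. Jacobson, \emph{Lie algebras}, Interscience, 1962.

\bibitem[Ka]{Ka} M. Kakde, \emph{The main conjecture of Iwasawa theory for totally real fields}, Invent. Math. 193 (2013), 539--626.

\bibitem[Ko]{Ko} H. Koch, \emph{Galois theory of $p$-extensions}, Springer, 2002.

\bibitem[Lab]{Lab} J. Labute, \emph{Mild pro-$p$-groups and Galois groups of $p$-extensions of $\bQ$}, J. reine angew. Math. 596 (2006), 155--182.

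\bibitem[Laz]{Laz} M. Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math. IH\'ES 26 (1965).

\bibitem[Le]{Le} P. L\'evy, \emph{Sur les s\'eries dont les termes sont des variables \'eventuelles ind\'ependantes}, Studia Math. 3 (1931), 119--155.

\bibitem[Mi]{Mi} J. S. Milne, \emph{Arithmetic duality theorems}, second edition, BookSurge, 2006.

\bibitem[NH]{NH} J. Nakagawa, K. Horie, \emph{Elliptic curves with no rational points}, Proc. Amer. Math. Soc. 104 (1988), 20--24.

\bibitem[NSW]{NSW} J. Neukirch, A. Schmidt, K. Wingberg, \emph{Cohomology of number fields}, second edition, Springer, 2008.

\bibitem[Ol]{Ol} R. Oliver, \emph{Whitehead groups of finite groups}, London Math. Soc. Lecture Note Series 132, Cambridge University Press, 1988.

\bibitem[Qu]{Qu} D. Quillen, \emph{On the associated graded ring of a group ring}, J. Algebra 10 (1968), 411--418.

\bibitem[RW]{RW} J. Ritter, A. Weiss, \emph{On the ``main conjecture'' of equivariant Iwasawa theory}, J. Amer. Math. Soc. 24 (2011), 1015--1050.

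\bibitem[SZ]{SZ} M. Shusterman, G. Zimmerman, \emph{Properties of the Sawin--Wood model for unramified Galois groups of global fields}, arXiv:2611.33073.

\bibitem[Si]{Si} C. L. Siegel, \emph{\"Uber die Fourierschen Koeffizienten von Modulformen}, Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II (1970), 15--56.

\bibitem[Wa]{Wa} L. Washington, \emph{Class numbers and $\bZ_p$-extensions}, Math. Ann. 214 (1975), 177--193.

\end{thebibliography}

\end{document}
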